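\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,bm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\qed}{\hfill$\square$\medskip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
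\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\begin{center}
{\LARGE\bf A Derrida--Lebowitz--Speer formula in every dimension\\[2mm]
for the multispecies stirring process with open boundaries}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{1.5em}

\begin{abstract}
\noindent
We consider the stirring process with any number of species and any maximal occupancy, on the lattice approximation of a smooth domain $D$ of any dimension, with reservoirs of varying composition along the boundary. We prove that the large deviation functional of the stationary density is
\[
\cI(\rho)=\sup_b\Big\{\int_D\sum_A\rho_A\log\frac{\rho_A}{F^b_A}\,dx-\int_0^\infty\!\!\int_D|b|^2\,dx\,ds\Big\},
\]
where $F^b(x)$ is the mean composition of the reservoir that absorbs a \emph{single} Brownian dual particle, started at $x$ and given the drift $-2b$. On the chain this collapses to the formula of Derrida, Lebowitz and Speer. The same variational problem gives the large deviations of the absorption of macroscopically many dual particles. For smooth, strictly positive reservoir densities we show that the optimal drift is unique and that it determines the weight of every configuration up to a subexponential factor. We then prove the hydrodynamic limit of the time-reversed process, which macroscopic fluctuation theory takes as a postulate.
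\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Motivations.}
Away from equilibrium, the closest substitute for a free energy is the large deviation functional of the stationary density. Derrida, Lebowitz and Speer \cite{DLS} computed it for the symmetric exclusion process on a chain between reservoirs of densities $\alpha\neq\beta$:
\begin{equation}\label{dls}
\cI(\rho)=\sup_F\int_0^1\Big\{\rho\log\frac{\rho}{F}+(1-\rho)\log\frac{1-\rho}{1-F}+\log\frac{F'}{\beta-\alpha}\Big\}\,dx ,
\end{equation}
where $F$ runs over monotone profiles joining $\alpha$ to $\beta$. The formula was recovered from macroscopic fluctuation theory in \cite{B02,B03}, and Vanicat \cite{Van} found its multispecies version. These calculations rest on the matrix product ansatz, or on a change of variables that linearizes the macroscopic equations. Both devices are one-dimensional.

For $d\ge2$ and one species, Farfan \cite{Far}, following Bodineau and Giacomin \cite{BG}, proved that the functional exists and equals the quasi-potential, which is the least action of a nonlinear controlled diffusion equation. Its value has been studied perturbatively \cite{BD,SS}, but we know of no analogue of \eqref{dls}. For several species, dynamical large deviations on a ring were proved in \cite{CRW}, where the steady state is named as the goal.

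We start from the duality of Casini, Frassek and Giardin\`a \cite{CFG}. On any graph it expresses the steady state through absorption probabilities of dual particles, which they evaluated for the integrable chain. Here we evaluate these probabilities in any dimension, at exponential order, for a macroscopic number of particles. It turns out that the interaction between dual particles can be traded for a common drift. The particles become independent Brownian motions with drift $-2b(s,x)$, the drift costs $\iint|b|^2$, and one optimizes over $b$.

\paragraph{The model.}
We take the process of \cite{CFG}, with $N-1$ species and at most $\nu$ particles per site. The graph is the set of lattice points of a smooth domain. Every boundary site touches a reservoir whose composition may vary along the boundary. No integrability is available when $d\ge2$ or $\nu\ge2$. The main formula is, to our knowledge, new already for the ordinary exclusion process ($N=2$, $\nu=1$) in two dimensions.

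\paragraph{Organization of the paper and main results.}
Section~\ref{sec2} defines the process and the dual particle with drift. Section~\ref{sec3} states the variational formula (Theorem~\ref{main}), describes the optimal drift (Theorem~\ref{drift}), and derives \eqref{dls} by completing a square. Section~\ref{sec4} contains the macroscopic part of the proof and Section~\ref{sec5} the microscopic part. Section~\ref{sec6} gives the large deviations of the absorption points of the dual particles (Theorem~\ref{abs}) and the hydrodynamic limit of the time-reversed process (Theorem~\ref{rev}). The existence of such a limit is one of the assumptions of \cite{B02}, and we are not aware of an earlier proof in $d\ge2$ for a model with a non-local functional. A replacement estimate is proved in Appendix~\ref{app}.

For $d\ge2$ our formula remains a supremum over space-time fields. We do not claim that the time variable can be eliminated, as it can on the chain.

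\paragraph{Earlier ideas used here.}
The drift is introduced by a Hubbard--Stratonovich linearization. The resulting forward-backward system has the structure of a mean field game, and the identities \eqref{mono} and \eqref{verif} are instances of the monotonicity argument of Lasry and Lions \cite{LL}. Our variables extend the auxiliary profile of \cite{B02} and the spin coordinates of \cite{TKL}. The exponential test function in Lemma~\ref{sub} is of the kind used for parabolic systems in \cite{LSU}. The microscopic estimates adapt the method of Kipnis, Olla and Varadhan \cite{KOV,KL}.

\section{The stirring process with open boundaries}\label{sec2}

\subsection{The process generator}
Let $D$ be a bounded, connected open set with smooth boundary, either in $\R^d$ or in $\R\times(\R/\mathbb Z)^{d-1}$. The graph has vertex set $V_L=D\cap L^{-1}\mathbb Z^d$ and nearest-neighbour edges. Let $\partial V_L$ be the set of vertices with fewer than $2d$ neighbours. There are $O(L^{d-1})$ of them, and each such $x$ is within $1/L$ of a nearest point $\hat x\in\partial D$.

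The indices $A,B\in\{1,\dots,N\}$ label the species and the holes, and we call them colours. Let $\cS\subset\R^N$ be the simplex of probability vectors. The reservoirs are given by a continuous map $\gamma:\partial D\to\cS$. We call $\gamma$ \emph{regular} if it is smooth and all its entries are at least some $\kappa>0$. Its harmonic extension is denoted by $\bar\rho$.

A configuration $\bm n=(n^x_A)$ satisfies $\sum_An^x_A=\nu$ at each site. For a fixed $\Gamma>0$ the generator is
\begin{align*}
\cL f(\bm n)={}&\sum_{\{x,y\}}\sum_{A,B}n^x_An^y_B\big[f(\bm n-\bm\delta^x_A+\bm\delta^x_B+\bm\delta^y_A-\bm\delta^y_B)-f(\bm n)\big]\\
&+\Gamma\sum_{x\in\partial V_L}\sum_{A,B}\gamma_A(\hat x)\,n^x_B\big[f(\bm n+\bm\delta^x_A-\bm\delta^x_B)-f(\bm n)\big],
\end{align*}
where the first sum is over edges. We speed up time by $L^2/\nu$ and put $M=\nu L^d$.

\paragraph{Notation.}
The bracket $\la\cdot,\cdot\ra$ sums over colours, and a dot is the scalar product of $\R^d$. Products, quotients, logarithms and exponentials of vectors in $\R^N$ are taken entrywise, and $\one=(1,\dots,1)$. An integral without limits is over $D$. For $\rho\in\R^N$ and $p,q\in(\R^d)^N$ we write
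\[
(\chi(\rho)p)_A=\rho_A\big(p_A-\la\rho,p\ra\big),\qquad \Cov_\rho(p,q)=\sum_A(\chi(\rho)p)_A\cdot q_A,\qquad \Var_\rho(p)=\Cov_\rho(p,p).
\]
Let $\cM$ be the set of measurable profiles $D\to\cS$, with the weak topology of $L^2$. It is compact and metrizable. The empirical profile $\pi\in\cM$ takes at each point of $D$ the value $n^x/\nu$, where $x\in V_L$ is a nearest vertex.

\subsection{Slots and duality}
Give each site $\nu$ slots, so that the set of slots is $\Lambda=V_L\times\{1,\dots,\nu\}$. Slot $i$ has position $x_i$ and colour $\tau_i$. Let $\partial\Lambda$ be the set of slots over $\partial V_L$, and put $\alpha^i=\gamma(\hat x_i)$ for $i\in\partial\Lambda$. A \emph{bond} $e=(i,j)$ is a pair of slots such that $L(x_j-x_i)$ is the $k$-th coordinate vector for some $k=k(e)$.

Let each bond swap its colours at rate $L^2/\nu$, and let each $i\in\partial\Lambda$ redraw its colour from $\alpha^i$ at rate $\Gamma L^2/\nu$. The occupation numbers then evolve with generator $L^2\cL/\nu$. We write $r(\tau,\tau')$, $p_t$ and $\mu$ for the rates, the semigroup and the stationary law of the slot process. By symmetry, the stationary probability of $\bm n$ is $\mu(\tau)\prod_x\binom{\nu}{n^x_1,\dots,n^x_N}$ for any $\tau$ representing $\bm n$. For a profile $g$ we set $g^\otimes(\tau)=\prod_ig_{\tau_i}(x_i)$.

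Now read the Poisson clocks backwards in time. The content of each slot follows a labelled \emph{dual particle}. Dual particles are stirred, and a particle on $i\in\partial\Lambda$ is absorbed, at the point $\hat x_i$, at rate $\Gamma L^2/\nu$. Start with one particle in every slot, and let $Y_i\in\partial D$ be the point that absorbs particle $i$. Given the clocks, the stationary colours are independent with laws $\gamma(Y_i)$. Hence
\begin{equation}\label{dual}
\mu(\tau)=\E\prod_{i\in\Lambda}\gamma_{\tau_i}(Y_i).
\end{equation}
This is the absorbing duality of \cite[Theorem 1]{CFG} for a full dual configuration.

\subsection{One dual particle in a drift field}
Let $\cB$ be the set of bounded measurable fields $b:(0,\infty)\times D\to\R^d$ with $\|b\|^2:=\int_0^\infty\!\!\int|b|^2<\infty$. For $b\in\cB$ consider the diffusion
\[
dX_s=-2b(s,X_s)\,ds+\sqrt2\,dW_s,
\]
stopped at its exit time $\sigma$ from $D$. Let $\omega^b_x$ be the law of $X_\sigma$ when $X_0=x$, and define
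\[
u^b(s,x)=\E\big[\gamma(X_\sigma)\mid X_s=x\big],\qquad F^b(x)=u^b(0,x)=\int_{\partial D}\gamma\,d\omega^b_x .
\]
For regular $\gamma$, the function $u^b$ is the unique bounded solution of the linear problem
\begin{equation}\label{back}
-\partial_su=\Delta u-2b\cdot\nabla u,\qquad u=\gamma\ \text{ on }\partial D,
\end{equation}
that lies in $W^{2,1}_p((0,T)\times D)$ for all $p,T<\infty$ \cite{LSU,Kry}. It takes values in $\cS$, its entries are at least $\kappa$, and its gradient is bounded.

\section{The steady state in any dimension}\label{sec3}

\subsection{The variational formula}
\begin{theorem}[Derrida--Lebowitz--Speer formula in any dimension]\label{main}
\leavevmode
\begin{enumerate}
\item[(i)] For every continuous $\gamma:\partial D\to\cS$, the stationary empirical profile satisfies a large deviation principle in $\cM$ with speed $M$ and rate function
\begin{equation}\label{rate}
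\cI(\rho)=\sup_{b\in\cB}\Big\{\int\sum_{A=1}^N\rho_A\log\frac{\rho_A}{F^b_A}-\|b\|^2\Big\}.
\end{equation}
For every continuous $h:\bar D\to\R^N$,
\begin{equation}\label{pressure}
\lim_{L\to\infty}\frac1M\log\E_\mu\exp\Big(\sum_{i}h_{\tau_i}(x_i)\Big)=\inf_{b\in\cB}\Big\{\int\log\la F^b,e^h\ra+\|b\|^2\Big\}.
\end{equation}
\item[(ii)] If $\gamma$ is regular, then
\begin{equation}\label{point}
\lim_{L\to\infty}\max_\tau\Big|\frac1M\log\mu(\tau)-\cF(\pi(\tau))\Big|=0,\qquad
\cF(\rho):=\inf_{b\in\cB}\Big\{\int\la\rho,\log F^b\ra+\|b\|^2\Big\}.
\end{equation}
\end{enumerate}
\end{theorem}

The functional does not depend on $\nu$ or $\Gamma$, and it is convex. Part (i) includes reservoirs that inject a single colour. Every trial field gives a lower bound on $\cI$ at the price of solving a linear equation. The choice $b=0$ gives $\cI(\rho)\ge\int\la\rho,\log(\rho/\bar\rho)\ra$, so fluctuations are never more likely, at exponential order, than under local equilibrium.

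\subsection{The optimal drift}
Let $\lambda>0$ be the principal Dirichlet eigenvalue of $-\Delta$ in $D$.

\begin{theorem}[The optimal drift]\label{drift}
Let $\gamma$ be regular and $\rho_0\in\cM$. The system
\begin{equation}\label{sys}
\begin{gathered}
-\partial_su=\Delta u-2b\cdot\nabla u,\qquad \partial_sv=\Delta v+2\dv(b\,v),\qquad b=\la v,\nabla u\ra,\\
u=\gamma\ \text{ and }\ v=\one\ \text{ on }\partial D,\qquad u(0)\,v(0)=\rho_0,
\end{gathered}
\end{equation}
has a solution with the following properties.
\begin{enumerate}
\item[(a)] The functions $u=u^b$ and $v$ are smooth and positive on $(0,\infty)\times\bar D$, and $\rho:=uv$ takes values in $\cS$. As $s\downarrow0$, $u(s)\to u(0)$ in $C^1$ and $\rho(s)\to\rho_0$ in $L^1$.
\item[(b)] $\|u(s)-\bar\rho\|_{C^1}+\|v(s)-\one\|_\infty\le Ce^{-\lambda s/2}$, with $C$ independent of $\rho_0$.
\end{enumerate}
For any such solution, $b$ is the unique minimizer in the definition of $\cF(\rho_0)$. Put $F[\rho_0]=u(0)$. Then $F[\cdot]$ and $\cF$ are real-analytic on $\cM$ for the $L^\infty$ norm, the derivative of $\cF$ is $\log F[\cdot]$, and $\cF$ is weakly continuous.
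\end{theorem}

Analytic means here that near each point of $\cM$ the map is the restriction of an analytic map on a ball of $L^\infty(D;\R^N)$. In particular the Lagrangian phase transitions found in other boundary-driven systems \cite{B10,BKP} do not occur. Applying the theorem to time shifts of $(u,v)$ gives
\begin{equation}\label{flow}
u(s)=F[\rho(s)]\qquad\text{for all }s\ge0 .
\end{equation}

\subsection{Example: the chain and the slab}
Let $D=(0,1)$, with strictly positive reservoir compositions $\alpha\ne\beta$ at $0$ and $1$. Then $u^b=\alpha+(\beta-\alpha)\phi$, where $\phi(s,x)$ is the probability of leaving through $1$. Suppose $\phi$ is smooth with $\phi'>0$, and put $q=\phi''/\phi'$. We have $\partial_s\phi=(2b-q)\phi'$, and $\partial_s\phi$ vanishes at both ends. An integration by parts gives
\begin{equation}\label{square}
\frac d{ds}\int\log\phi'=\int(2b-q)\,q=\int b^2-\int(b-q)^2 .
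\end{equation}
Since $\phi'\to1$ as $s\to\infty$, it follows that $-\|b\|^2\le\int\log\phi'(0,x)\,dx$, with equality when $b=q$.

Equality is reached for every smooth $\phi_0$ with $\phi_0'>0$, $\phi_0(0)=0$ and $\phi_0(1)=1$. Indeed, let $\phi$ be the heat flow started from $\phi_0$ and take $b=\phi''/\phi'$, which lies in $\cB$. Conversely, for the optimal drift $\phi'$ is positive at positive times, by the maximum principle for its no-flux equation. So \eqref{square} applies to the profiles $\rho(s)$, and it remains to let $s\downarrow0$, both sides of the following identity being continuous in $L^1$. We obtain
\[
\cI(\rho)=\sup_{\phi_0}\int_0^1\Big\{\sum_A\rho_A\log\frac{\rho_A}{\alpha_A+(\beta_A-\alpha_A)\phi_0}+\log\phi_0'\Big\}\,dx .
\]
This is \eqref{dls} for $N=2$ and the formula of \cite{Van} for $\nu=1$. Here it holds for every $\nu$. A solution of \eqref{sys} on $(0,1)$ also solves it on the slab $(0,1)\times(\R/\mathbb Z)^{d-1}$, so the same formula holds there for profiles that depend only on the first coordinate.

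\subsection{Strategy}
Apply the transposed generator to a slowly varying product measure $u^\otimes$, and let $K=\log u$. To leading order this multiplies the measure by a functional of $\pi$ whose only nonlinear term is $-M\int|\la\pi,\nabla K\ra|^2$. The inequality $-|X|^2\le|b|^2-2b\cdot X$ makes the functional linear, and \eqref{back} then cancels all dependence on $\pi$. This bounds $\mu(\tau)$ from above for every $b$.

The bound is sharp if $b=\la\pi,\nabla K\ra$ along the typical trajectory of a tilted process, and this condition is \eqref{sys}. The main difficulty is to solve \eqref{sys} globally. The equation for $u$ is a system with quadratic growth in the gradient, and such systems can develop singularities. This one does not, because all components share the same drift.

\section{Proof of Theorem \ref{drift}}\label{sec4}
We write \eqref{sys} as a fixed point equation, bound its solutions uniformly in $\rho_0$, and solve it by continuation from $\rho_0=\bar\rho$. We then check optimality. Constants in this section depend only on $D$ and $\gamma$.

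\subsection{A fixed point equation}
Let $P_s$ be the Dirichlet heat semigroup. The standard kernel estimates \cite[Ch.~IV]{LSU} give, with $k(s)=C(1+s^{-1/2})e^{-\lambda s}$,
\begin{equation}\label{heat}
\|P_sf\|_\infty\le Ce^{-\lambda s}\|f\|_\infty,\qquad\|P_sf\|_{C^1}\le k(s)\|f\|_\infty,\qquad\|P_s\dv G\|_\infty\le k(s)\|G\|_\infty .
\end{equation}
Let $\mathbb X$ be the Banach space of pairs $(w,y)$ such that $w:(0,\infty)\times\bar D\to\R^N$ is continuous, $y\in C([0,\infty);C^1(\bar D;\R^N))$ satisfies $\la\one,y\ra=0$, and
\[
\sup_{s>0}\,e^{\lambda s/4}\big(\|w(s)\|_\infty+\|y(s)\|_{C^1}\big)<\infty .
\]
Put $v=\one+w$ and $u=\bar\rho+y$. Since $\la\one,\nabla u\ra=0$, we have $b:=\la v,\nabla u\ra=\la w,\nabla u\ra$. Define
\[
\cA G(s)=2\int_0^sP_{s-t}\dv G(t)\,dt,\qquad \cA'f(s)=-2\int_s^\infty P_{t-s}f(t)\,dt .
\]
The integral form of \eqref{sys} is $(w,y)=\Phi(w,y;\rho_0)$, where
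\begin{equation}\label{fix}
\Phi(w,y;\rho_0)=\Big(P_s\big(\rho_0/u(0)-\one\big)+\cA(b\,v),\ \ \cA'(b\cdot\nabla u)\Big).
\end{equation}
By \eqref{heat}, $\Phi$ is an analytic map into $\mathbb X$ on the open subset of $\mathbb X\times L^\infty$ where $u(0)>0$ on $\bar D$. We shall use the following compactness property.

\medskip\noindent
(C) \emph{If $G$ and $f$ range over functions bounded by $Ce^{-\lambda s/2}$, with $\la\one,f\ra=0$, then $(\cA G,\cA'f)$ ranges over a relatively compact subset of $\mathbb X$.}
\medskip

\noindent
Indeed, $\cA G$, $\cA'f$ and $\nabla\cA'f$ are $O(e^{-\lambda s/2})$ by \eqref{heat}, and they are uniformly H\"older continuous on bounded time intervals.

At a fixed point, $v$ and $\nabla u$ are therefore H\"older continuous for $s>0$, and so is $b$. The Schauder estimates now give one more derivative of $v$ and of $\nabla u$ at each step. Hence $u$ and $v$ are smooth on $(0,\infty)\times\bar D$. The same argument applies to the linearized equation. Also $v(s)\to v(0):=\rho_0/u(0)$ in $L^1$ as $s\downarrow0$.

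Since $u$ is a bounded solution of \eqref{back}, we have $u=u^b\ge\kappa$. In the variables $K=\log u$ and $\rho=uv$, a direct computation turns \eqref{sys} into
\begin{equation}\label{ham}
\partial_s\rho=\Delta\rho-2\dv\big(\chi(\rho)\nabla K\big),\qquad
\partial_sK_A+\Delta K_A+|\nabla K_A|^2=2b\cdot\nabla K_A,\qquad b=\la\rho,\nabla K\ra .
\end{equation}

\subsection{A priori bounds}
A function $\varphi$ is subcaloric if $(\partial_t-\Delta)\varphi\le0$. We write $|\nabla z|$ for the Euclidean norm of the full gradient.

\begin{lemma}\label{sub}
Let $z$ be a smooth $\R^N$-valued solution of $\partial_tz=\Delta z+2\beta\cdot\nabla z$, where $|\beta|\le\kappa^{-1}|\nabla z|$. Then $\varphi_c(z)=\exp\big(|z-c|^2/(2\kappa^2)\big)$ is subcaloric for every $c\in\R^N$.
\end{lemma}
\textbf{Proof.} With $q=|z-c|^2$ and $a=1/(2\kappa^2)$,
\[
(\partial_t-\Delta)e^{aq}=ae^{aq}\big(2\beta\cdot\nabla q-a|\nabla q|^2-2|\nabla z|^2\big)\le ae^{aq}\big(|\beta|^2/a-2|\nabla z|^2\big)\le0 .
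\]
\qed

\begin{lemma}\label{apriori}
Every fixed point of \eqref{fix} with $\rho_0\in\cM$ has properties (a) and (b).
\end{lemma}
\textbf{Proof.}
\emph{Step 1: positivity.} Suppose $g$ is smooth, solves $\partial_sg=\Delta g+2\dv(bg)$, and satisfies $g\le0$ on $\partial D$. Then $\int g^+$ is non-increasing. Taking $g=-v_A$ gives $v\ge0$, and the strong maximum principle gives $v>0$ for $s>0$.

Summing the first equation of \eqref{ham} over colours shows that $g=\pm(\la u,v\ra-1)$ solves the same equation, with zero initial and boundary values. So $\la u,v\ra=1$, which proves (a). It follows that $Z:=\la\one,v\ra\le1/\kappa$ and $|b|\le\kappa^{-1}|\nabla u|$.

\emph{Step 2: $|\nabla u|\le C$.} Otherwise there are fixed points $u_n$ with $G_n=\sup|\nabla u_n|\to\infty$. Choose $s_n>0$ and $x_n$ with $|\nabla u_n(s_n,x_n)|\ge G_n/2$, and set
\[
z_n(t,\xi)=u_n\big(s_n-t/G_n^2,\ x_n+\xi/G_n\big),\qquad t\le0 .
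\]
Each $z_n$ takes values in $\cS$, has $|\nabla z_n|\le1$, and satisfies the hypothesis of Lemma~\ref{sub}. In particular $(\partial_t-\Delta)z_n$ is uniformly bounded.

Along a subsequence the rescaled domains converge to $\R^d$ or to a half-space. In the second case the boundary values converge smoothly to a constant $c$. By the interior and boundary $W^{2,1}_p$ estimates, a further subsequence converges locally uniformly, together with its gradient and up to the boundary, to a limit $z$. This limit satisfies $|\nabla z(0,0)|\ge1/2$, and every $\varphi_{c'}(z)$ is bounded and subcaloric on $t\le0$. We show that $z$ is constant, which is a contradiction.

In a half-space, $\varphi_c(z)-1$ is nonnegative, bounded, subcaloric and zero on the boundary. Brownian motion leaves a half-space almost surely, so this function vanishes and $z\equiv c$.

In $\R^d$, let $g_T$ be the heat kernel at time $T$, and let $m_T$ be the law of $z(-T,\xi)$ when $\xi$ has density $g_T$. Let $m$ be a weak limit point of $m_T$ as $T\to\infty$. It is supported in the closure $\mathcal R$ of the range of $z$. For fixed $(t,\xi)$ and any $c'$,
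\[
\varphi_{c'}(z(t,\xi))\le\int_{\R^d}g_{T+t}(\xi-\xi')\,\varphi_{c'}(z(-T,\xi'))\,d\xi',
\qquad\|g_{T+t}(\xi-\cdot)-g_T\|_{L^1}\to0 .
\]
Hence $\int\varphi_{c'}\,dm=\max_{\mathcal R}\varphi_{c'}$. So every point in the support of $m$ is a farthest point of $\mathcal R$ from $c'$, whatever $c'$ is. Taking $c'$ itself in the support of $m$ shows that $\mathcal R$ is a single point.

\emph{Step 3: decay.} Let $z=v/Z$. Since $Z$ solves the same equation as each $v_A$,
\[
\partial_sz=\Delta z+2\beta\cdot\nabla z,\qquad\beta=b+\nabla\log Z .
\]
Differentiating $\la u,v\ra=1$ gives $\la u,\nabla v\ra=-b$, that is $\beta=-Z\la u,\nabla z\ra$. So Lemma~\ref{sub} applies. The function $\varphi_{\one/N}(z)-1$ is subcaloric, bounded by a constant, and zero on $\partial D$. By \eqref{heat} it is at most $Ce^{-\lambda s}$, so $|z-\one/N|\le Ce^{-\lambda s/2}$.

As $v=z/\la u,z\ra$ and $\la u,z\ra\ge\kappa$, we get $|w|\le Ce^{-\lambda s/2}$. By Step 2, $b=\la w,\nabla u\ra$ obeys the same bound. Then so does $\|y(s)\|_{C^1}$, by \eqref{heat} and \eqref{fix}.
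\qed

\subsection{Existence and analyticity}
\begin{lemma}\label{inv}
At a fixed point with $\rho_0\in\cM$, the operator $I-D\Phi$ is invertible on $\mathbb X$. Here $D\Phi$ is the derivative in $(w,y)$.
\end{lemma}
\textbf{Proof.} Define
\[
\mathcal N(\dot w,\dot y)=\Big(\cA\big(\la\dot w,\nabla\bar\rho\ra\,\one\big),\ \cA'\big(\la\dot w,\nabla\bar\rho\ra\cdot\nabla\bar\rho\big)\Big).
\]
Its first component is proportional to $\one$, and $\la\one,\nabla\bar\rho\ra=0$. Thus $\mathcal N^2=0$ and $I-\mathcal N$ is invertible.

The operator $D\Phi-\mathcal N$ has two kinds of terms. The term $-P_s(\rho_0\dot y(0)/u(0)^2)$ is compact, because $C^1$ embeds compactly in $L^\infty$. In all other terms the argument of $\cA$ or $\cA'$ contains a factor $w$ or $\nabla y$, so they are compact by (C). Hence $I-D\Phi$ is Fredholm of index zero, and it suffices to prove injectivity.

Let $(\dot v,\dot u)$ be in the kernel, and put $\dot K=\dot u/u$ and $\dot\rho=\dot uv+u\dot v$. Both vanish on $\partial D$ and as $s\to\infty$, and $\dot\rho(s)\to0$ in $L^1$ as $s\downarrow0$. With $\mathcal H(\rho,p)=\Var_\rho(p)$, equations \eqref{ham} read
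\[
\partial_s\rho=\Delta\rho-\dv\partial_p\mathcal H(\rho,\nabla K),\qquad\partial_sK=-\Delta K-\partial_\rho\mathcal H(\rho,\nabla K).
\]
Linearize and integrate by parts. The Laplacians and the mixed derivatives of $\mathcal H$ cancel, leaving
\begin{equation}\label{mono}
\frac d{ds}\int\la\dot\rho,\dot K\ra=2\int\Big(\Var_\rho(\nabla\dot K)+|\la\dot\rho,\nabla K\ra|^2\Big).
\end{equation}
The left side integrates to zero over $(0,\infty)$, so $\Var_\rho(\nabla\dot K)=0$. Since $\rho>0$ and $\dot K=0$ on $\partial D$, the entry $\dot K_A$ does not depend on $A$. Together with $\la u,\dot K\ra=\la\one,\dot u\ra=0$, this gives $\dot u=0$. Finally $\dot v=\cA(\la\dot v,\nabla u\ra v+b\dot v)$, so $\dot v=0$ by \eqref{heat} and Gronwall's inequality.
\qed

Consider the set of $\rho_0\in\cM$ for which a fixed point exists, with the $L^\infty$ topology. It contains $\bar\rho$, with $w=y=0$. It is open in $\cM$ by Lemma~\ref{inv} and the implicit function theorem, which also gives an analytic local branch of fixed points.

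It is closed as well. Suppose $\rho_0^n\to\rho_0$ uniformly. By Lemma~\ref{apriori} and (C), the terms $\cA(b_nv_n)$ and $\cA'(b_n\cdot\nabla u_n)$ converge in $\mathbb X$ along a subsequence. Then $\rho_0^n/u_n(0)$ converges uniformly, and the fixed points converge to a fixed point for $\rho_0$. As $\cM$ is convex, a solution exists for every $\rho_0\in\cM$.

\subsection{Optimality}
Let $(u,v,b)$ be a solution with properties (a) and (b), and write $J(b')=\int\la\rho_0,\log F^{b'}\ra+\|b'\|^2$. For $b'\in\cB$ put $K'=\log u^{b'}$ and $\delta=K'-K$. On $\partial D$ we have $\delta=0$, and $\la\rho,\nabla\delta\ra=\la\one,\nabla u^{b'}-\nabla u\ra=0$. So the first equation of \eqref{ham} gives, without boundary terms,
\[
\frac d{ds}\int\la\rho,\delta\ra=\int\Big(\la\rho,(\partial_s+\Delta)\delta\ra+2\Cov_\rho(\nabla K,\nabla\delta)\Big).
\]
By \eqref{back},
\[
\la\rho,(\partial_s+\Delta)K'\ra=|b'|^2-|b'-\la\rho,\nabla K'\ra|^2-\Var_\rho(\nabla K').
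\]
The same holds for $K$ and $b$, and there the middle term is zero. Moreover $u^{b'}-\bar\rho=\cA'(b'\cdot\nabla u^{b'})$ tends to zero in $L^2$ as $s\to\infty$, because $\nabla u^{b'}$ is bounded and $\|b'\|<\infty$. Integrating over $s$ yields
\begin{equation}\label{verif}
J(b')-J(b)=\int_0^\infty\!\!\int\Big(|b'-\la\rho,\nabla K'\ra|^2+\Var_\rho(\nabla\delta)\Big)\ \ge\ 0 .
\end{equation}
If equality holds, then $\delta_A$ does not depend on $A$. Since $u$ and $u^{b'}$ are probability vectors, $\delta=0$, and so $b'=\la\rho,\nabla K\ra=b$. Thus $b$ is the unique minimizer.

Consequently $F[\rho_0]$ and $\cF(\rho_0)=\int\la\rho_0,\log u(0)\ra+\|b\|^2$ can be computed on the analytic local branches, so they are analytic. Using the minimizer for one profile as a competitor for another gives
\[
\int\la\rho'-\rho,\log F[\rho']\ra\le\cF(\rho')-\cF(\rho)\le\int\la\rho'-\rho,\log F[\rho]\ra .
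\]
This identifies the derivative. It also proves weak continuity, since by (b) the functions $\log F[\rho]$ form a relatively compact subset of $C(\bar D)$.
\qed

\section{Proof of Theorem \ref{main}(ii)}\label{sec5}
In this section $\gamma$ is regular. We first replace $\mu$ by a product measure evolved for a long finite time. We then compute that evolution by a Feynman--Kac formula, and finally insert the optimal drift. Smooth functions on $\bar D$ are extended smoothly to a neighbourhood when needed.

\subsection{Loss of memory}
\begin{lemma}\label{mem}
For every $\eps>0$ there is $T_0$ with the following property. For $T\ge T_0$, all large $L$, every $g:\bar D\to\cS$ with entries at least $\kappa$, and every $\tau$,
\[
|\log(g^\otimes p_T)(\tau)-\log\mu(\tau)|\le\eps M .
\]
\end{lemma}
\textbf{Proof.} Let $S_T$ be the number of dual particles not absorbed by time $T$. The quantity $(g^\otimes p_T)(\tau)$ is given by \eqref{dual}, with the factor of each survivor replaced by $g_{\tau_i}$ at its position at time $T$. All factors lie in $[\kappa,1]$. So each of the two quantities is at least $\kappa^{|\Lambda|}$, and is at most $\kappa^{-\eps'M}$ times the other plus $\mathbb P(S_T>\eps'M)$. It suffices to show that, for any $\eps'>0$, this probability is at most $\kappa^{|\Lambda|}$ when $T$ is large.

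Let $z_t(i)$ be the probability that one dual particle started at $i$ survives to time $t$. Let $\psi$ solve $\Delta\psi=-1$ in $D$ with $\psi=0$ on $\partial D$. For a large constant $C_1$, the generator of the killed particle maps $\psi+C_1/L$ to a function that is at most $-1/2$. Indeed, the value is $-1+O(L^{-1})$ off $\partial\Lambda$, and at most $CL-\Gamma C_1L/\nu$ on $\partial\Lambda$. The mean lifetime is therefore bounded, and $z_T\le C/T$.

Next we use Liggett's comparison with independent particles \cite{Lig}. For $a>0$, put $q_t=1+(e^a-1)z_{T-t}$ and take the product of $q_t$ over the positions of the survivors. For independent particles this product is a martingale. For stirring it is a supermartingale: a bond with two occupied ends contributes $0$ in place of a positive multiple of $q(i)/q(j)+q(j)/q(i)-2\ge0$. Hence
\[
\mathbb P(S_T>\eps'M)\le\exp\big(Ce^a|\Lambda|/T-a\eps'M\big).
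\]
Since $|\Lambda|\le CM$, we conclude by choosing first $a$ and then $T$ large.
\qed

\subsection{A Feynman--Kac formula}
Fix $T>0$. In this subsection and the next, $b$ is any smooth field on $[0,T]\times\bar D$, and $u$ is any smooth, strictly positive, $\cS$-valued solution of \eqref{back} on that set. Let $K=\log u$ and $U_s=u(s)^\otimes$. Constants may depend on $u$, $b$ and $T$.

Let $\tilde\E_\tau$ be the expectation for the process started at $\tau$ with rates
\[
\tilde r_s(\tau,\tau')=r(\tau',\tau)\,U_s(\tau')/U_s(\tau).
\]
Write the master equation for $U_Tp_{T-s}$ and divide it by $U_s$. The Feynman--Kac formula gives
\begin{equation}\label{fk}
\frac{(U_Tp_T)(\tau)}{U_0(\tau)}=\tilde\E_\tau\exp\int_0^T\mathcal V_s(\tau(s))\,ds,
\end{equation}
where
\begin{equation}\label{pot}
\mathcal V_s=\sum_i\partial_sK_{\tau_i}(x_i)+\frac{L^2}\nu\sum_e\big(e^{\delta_eK}-1\big)+\frac{\Gamma L^2}\nu\sum_{i\in\partial\Lambda}\Big(\frac{\alpha^i_{\tau_i}}{u_{\tau_i}(x_i)}-1\Big).
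\end{equation}
Here $\delta_eg$ is the change of $\sum_ig_{\tau_i}(x_i)$ caused by the swap on $e$. Put $\Delta_Lg(x)=L^2\sum_y(g(y)-g(x))$, the sum being over the neighbours of $x$ in $V_L$. For smooth $g$ and $e=(i,j)$,
\begin{equation}\label{taylor}
\frac{L^2}\nu\sum_e\delta_eg=\sum_i\Delta_Lg_{\tau_i}(x_i),\qquad
L\,\delta_eg=\partial_{k(e)}g_{\tau_i}(x_i)-\partial_{k(e)}g_{\tau_j}(x_i)+O(1/L).
\end{equation}

For $\rho\in\cM$, let $\rho^\eps(x)$ be the average of $\rho$ over the part of $D$ in the cube of side $2\eps$ centred at $x$. A \emph{boundary term} is an expression $L\sum_{i\in\partial\Lambda}\psi_i(s,\tau_i)$, where the $\psi_i$ are uniformly bounded and $\la\alpha^i,\psi_i(s,\cdot)\ra=0$. A \emph{remainder} is the sum of a boundary term and
\begin{equation}\label{rem}
\frac1\nu\sum_{e=(i,j)}\phi^{k(e)}_{\tau_i\tau_j}(s,x_i)-M\int\sum_{k=1}^d\la\pi^\eps,\phi^k(s,\cdot)\,\pi^\eps\ra,
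\end{equation}
where $\phi^1,\dots,\phi^d$ are smooth $N\times N$ matrix fields. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{repl}
For each remainder $R$ there is $C$ such that, for small $\eps>0$, $L\ge L_0(\eps)$, $t\le T$ and all $\tau$,
\[
\tilde\E_\tau\exp\Big(\frac1\eps\Big|\int_0^tR_s(\tau(s))\,ds\Big|\Big)\le e^{CM}.
\]
\end{lemma}
By Jensen's inequality, it follows that
\begin{equation}\label{repl2}
\tilde\E_\tau\exp\Big|\int_0^tR\Big|\le e^{C\eps M},\qquad\tilde\E_\tau\Big|\int_0^tR\Big|\le C\eps M .
\end{equation}

We now expand \eqref{pot}. For $i\in\partial\Lambda$ we have $u(x_i)=\alpha^i+O(1/L)$. So $\alpha^i/u(x_i)-\one$ is $O(1/L)$, and its mean under $\alpha^i$ is $\sum_A(\alpha^i_A-u_A)^2/u_A=O(L^{-2})$. Likewise $\Delta_LK(x_i)$ is $O(L)$, and its mean under $\alpha^i$ is $O(1)$ because $\la u,\nabla K\ra=0$. Both contributions are therefore boundary terms, up to an error $O(M/L)$.

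Off $\partial\Lambda$ we have $\Delta_LK=\Delta K+O(1/L)$, and each slot lies on $2\nu$ bonds in each direction. Expanding the exponential to second order and using \eqref{taylor}, we obtain, up to a boundary term and $O(M/L)$,
\[
\mathcal V_s=\sum_i\big(\partial_sK_{\tau_i}+\Delta K_{\tau_i}+|\nabla K_{\tau_i}|^2\big)(x_i)-\frac1\nu\sum_{e=(i,j)}\partial_{k(e)}K_{\tau_i}(x_i)\,\partial_{k(e)}K_{\tau_j}(x_i).
\]
By \eqref{back}, the first summand equals $2b\cdot\nabla K_{\tau_i}$. Hence, for some remainder $R$ and all $L\ge L_0(\eps)$,
\begin{equation}\label{key}
\mathcal V_s=M\int\Big(|b|^2-|b-\la\pi^\eps,\nabla K\ra|^2\Big)+R_s+O(\eps M).
\end{equation}

\subsection{Bounds at finite time}
Given $\rho_0\in\cM$, consider the integral equation
\begin{equation}\label{mild}
\rho(t)-\bar\rho=P_t(\rho_0-\bar\rho)-2\int_0^tP_{t-s}\dv\big(\chi(\rho)\nabla K\big)(s)\,ds .
\end{equation}
Let $\rho$ and $\rho'$ be $\cS$-valued solutions with the same $\rho_0$, for functions $K$ and $K'$ with bounded gradients. By \eqref{heat} and Gronwall's inequality,
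\begin{equation}\label{stab}
\sup_{t\le T}\|\rho(t)-\rho'(t)\|_\infty\le C\sup_{t\le T}\|\nabla K(t)-\nabla K'(t)\|_\infty,
\end{equation}
where $C$ depends only on $D$, $T$ and the bounds on the gradients. In particular \eqref{mild} has at most one $\cS$-valued solution.

\begin{proposition}\label{finite}
Suppose that $\pi(\tau^L)\to\rho_0$ in $\cM$. Then \eqref{mild} has an $\cS$-valued solution $\rho$, and every limit point of
\[
\frac1M\log(U_Tp_T)(\tau^L)-\int\la\rho_0,K(0)\ra-\int_0^T\!\!\int|b|^2
\]
lies between $-\int_0^T\!\int|b-\la\rho,\nabla K\ra|^2$ and $0$.
\end{proposition}
\textbf{Proof.} We have $M^{-1}\log U_0(\tau^L)\to\int\la\rho_0,K(0)\ra$. The upper bound follows from \eqref{fk}, \eqref{key} and \eqref{repl2}, by dropping the negative square and letting $\eps\to0$.

For the lower bound we first show that, under $\tilde\E_{\tau^L}$, the path $(\pi(\tau(s)))_{s\le T}$ converges in probability to the solution of \eqref{mild}. Let $f$ be a smooth $\R^N$-valued function on $[0,T]\times\bar D$ that vanishes on $\partial D$. The martingale part of $\sum_if_{\tau_i}(s,x_i)$ has quadratic variation $O(M)$ in mean. Its drift is
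\[
\sum_i(\partial_sf+\Delta_Lf)_{\tau_i}(x_i)+\frac{L^2}\nu\sum_e\delta_eK\,\delta_ef+\frac{\Gamma L^2}\nu\sum_{i\in\partial\Lambda}\big(\la\alpha^i,f(x_i)\ra-f_{\tau_i}(x_i)\big)+O(M/L).
\]
When $f$ has compact support in $D$ the drift is $O(M)$. So the paths are tight in the Skorokhod space, and their limits are continuous and start at $\rho_0$.

For general $f$, the last sum in the drift is a boundary term, since $f=O(1/L)$ on $\partial V_L$. Summation by parts gives
\[
\sum_i\la\bar\rho,\Delta_Lf\ra(x_i)=-M\int\sum_A\nabla\bar\rho_A\cdot\nabla f_A+O(M/L)=O(M/L).
\]
After subtracting this sum, the values of $\Delta_Lf$ on $\partial\Lambda$ also form a boundary term, up to $O(M/L)$. By \eqref{taylor}, the drift is thus
\[
M\int\Big(\la\pi,\partial_sf\ra+\la\pi-\bar\rho,\Delta f\ra+2\Cov_{\pi^\eps}(\nabla K,\nabla f)\Big)+R_s+O(\eps M)
\]
for a remainder $R$. Use \eqref{repl2}, let $L\to\infty$ along a convergent subsequence, and then let $\eps\to0$. Almost every limit path $\rho$ satisfies
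\[
\Big[\int\la\rho-\bar\rho,f\ra\Big]_0^t=\int_0^t\!\!\int\Big(\la\rho-\bar\rho,(\partial_s+\Delta)f\ra+2\Cov_\rho(\nabla K,\nabla f)\Big).
\]
Choosing $f(s)=P_{t-s}g$ on $[0,t]$, for countably many $t$ and $g\in C_c^\infty(D;\R^N)$, gives \eqref{mild}. By uniqueness the whole sequence converges.

Now apply Jensen's inequality in \eqref{fk}, and use \eqref{key} and \eqref{repl2}. For fixed $\eps$, the functional $\int_0^T\!\int|b-\la\pi^\eps,\nabla K\ra|^2$ of the path is bounded and continuous. Letting $L\to\infty$ and then $\eps\to0$ gives the lower bound.
\qed

\subsection{Conclusion}
The space $\cM$ is compact and $\cF$ is continuous. It therefore suffices to prove that $M^{-1}\log\mu(\tau^L)\to\cF(\rho_0)$ whenever $\pi(\tau^L)\to\rho_0$, along any sequence of values of $L$. Let $(u,v,b)$ be given by Theorem~\ref{drift}. By \eqref{ham} and (a), $\rho=uv$ solves \eqref{mild} with $K=\log u$.

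For $\delta>0$, the shifts $u^\delta=u(\delta+\cdot)$ and $b^\delta=b(\delta+\cdot)$ are smooth on $[0,T]\times\bar D$. Let $K^\delta=\log u^\delta$, and let $\rho^\delta$ solve \eqref{mild} with $K^\delta$ and initial value $\rho_0$. Fix $\eps>0$ and $T\ge T_0(\eps)$. By Lemma~\ref{mem} and Proposition~\ref{finite}, every limit point of $M^{-1}\log\mu(\tau^L)$ differs from
\[
\int\la\rho_0,K(\delta)\ra+\int_\delta^{T+\delta}\!\!\int|b|^2
\qquad\text{by at most}\qquad
\eps+\int_0^T\!\!\int|b^\delta-\la\rho^\delta,\nabla K^\delta\ra|^2 .
\]
As $\delta\to0$, we have $\nabla K^\delta\to\nabla K$ uniformly, hence $\rho^\delta\to\rho$ uniformly by \eqref{stab}. Also $b^\delta\to b$ in $L^2$. Since $b=\la\rho,\nabla K\ra$, the last integral tends to zero. Letting $T\to\infty$ and then $\eps\to0$ gives the value $\int\la\rho_0,\log u(0)\ra+\|b\|^2=\cF(\rho_0)$.
\qed

\section{Absorption probabilities and time reversal}\label{sec6}

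\subsection{Absorption of macroscopically many dual particles}
The law of $(Y_i)$ does not involve $N$ or $\gamma$. Consider the following measures on $\bar D\times\partial D$:
\[
m_L=\frac1M\sum_{i\in\Lambda}\delta_{(x_i,Y_i)},\qquad m^b(dx,dy)=dx\,\omega^b_x(dy).
\]
We write $H(m|m')=\int\log(dm/dm')\,dm$, with the value $+\infty$ if $m$ is not absolutely continuous with respect to $m'$.

\begin{theorem}[Absorption probabilities]\label{abs}
The measures $m_L$ satisfy a large deviation principle for the weak topology, with speed $M$. The rate function is
\[
\sup_{b\in\cB}\big\{H(m|m^b)-\|b\|^2\big\}
\]
when the first marginal of $m$ is Lebesgue measure on $D$, and $+\infty$ otherwise.
\end{theorem}
\textbf{Proof of Theorem~\ref{abs} and of Theorem~\ref{main}(i).}
For a bounded function $f$ on $\bar D\times\partial D$, put
\[
\cG_b(f)=\int\log\Big(\int_{\partial D}e^{f(x,y)}\omega^b_x(dy)\Big)dx+\|b\|^2,\qquad\cG(f)=\inf_{b\in\cB}\cG_b(f).
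\]
We claim that for continuous $f$,
\begin{equation}\label{lap}
\lim_{L\to\infty}\frac1M\log\E\exp\sum_if(x_i,Y_i)=\cG(f).
\end{equation}
Both sides are Lipschitz in the supremum norm, uniformly in $L$. So we may assume that $f(x,y)=g_A(y)$ for $x\in D_A$, where the $g_A$ are smooth and $D_1,\dots,D_{N-1}$ is a partition of $D$ into cells with negligible boundaries. Here $N$ is as large as we need. After subtracting a constant from $f$ we may also assume $\sum_Ae^{g_A}<1$.

Set $\gamma_A=e^{g_A}$ for $A<N$, and let $\gamma_N$ complete this to a probability vector. This $\gamma$ is regular. Let $\tau_i=A$ when $x_i\in D_A$. By \eqref{dual}, the expectation in \eqref{lap} is $\mu(\tau)$. The profiles $\pi(\tau)$ converge to the vector of indicator functions of the cells, at which $\cF$ takes the value $\cG(f)$. So \eqref{lap} follows from \eqref{point}.

The function $t\mapsto\cG(f+tf_1)$ is convex, as a limit of convex functions. It is also an infimum of functions whose second derivatives are at most $|D|\,\|f_1\|_\infty^2$, so it is semiconcave. It is therefore differentiable.

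We now use \cite[Corollary 4.6.14]{DZ}: an exponentially tight family in a locally convex space, whose limiting logarithmic moment generating function is finite and Gateaux differentiable, satisfies a large deviation principle with the Legendre transform as rate function. The $m_L$ lie in a compact set, so this applies. The rate function is $\sup_b\sup_f\{\int f\,dm-\cG_b(f)\}$.

Test functions $f(x)$ show that this is infinite unless the first marginal of $m$ is Lebesgue measure. In that case the inner supremum equals $H(m|m^b)-\|b\|^2$. The upper bound is the entropy inequality applied for each $x$. The lower bound follows from $\log t\le t-1$ and the formula $H(m|m^b)=\sup_f\{\int f\,dm-\int(e^f-1)\,dm^b\}$. This proves Theorem~\ref{abs}.

Now let $\gamma$ be any continuous map into $\cS$. By \eqref{dual},
\[
\E_\mu\exp\sum_ih_{\tau_i}(x_i)=\E\prod_i\la\gamma(Y_i),e^{h(x_i)}\ra .
\]
So \eqref{lap}, with $f(x,y)=\log\la\gamma(y),e^{h(x)}\ra$, gives \eqref{pressure}. The right side of \eqref{pressure} is again convex and semiconcave along every line. We repeat the last two paragraphs on $\bar D\times\{1,\dots,N\}$, with $F^b(x)$ in place of $\omega^b_x$, and obtain \eqref{rate}.
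\qed

\subsection{Hydrodynamic limit of the time-reversed process}
Let $(\tau(t))_{t\in\R}$ be the stationary process. The rates of its time reversal involve ratios of stationary weights and are not explicit. Its macroscopic behaviour is nevertheless determined by \eqref{sys}.

\begin{theorem}[Adjoint hydrodynamics]\label{rev}
Let $\gamma$ be regular, and let $\tau^L$ be any configurations with $\pi(\tau^L)\to\rho_0$. Let $\rho=uv$ be given by Theorem~\ref{drift}. For every $s>0$ and every neighbourhood $\mathcal O$ of $\rho(s)$ in $\cM$,
\[
\limsup_{L\to\infty}\frac1M\log\mathbb P\big(\pi(\tau(-s))\notin\mathcal O\ \big|\ \tau(0)=\tau^L\big)<0 .
\]
The limit solves the autonomous, non-local equation
\begin{equation}\label{adj}
\partial_s\rho=\Delta\rho-2\dv\big(\chi(\rho)\nabla\log F[\rho]\big)=-\Delta\rho+2\dv\Big(\chi(\rho)\nabla\frac{\delta\cI}{\delta\rho}\Big),\qquad\rho=\gamma\ \text{ on }\partial D .
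\end{equation}
\end{theorem}
Equation \eqref{adj} is the one predicted in \cite{B02}. The theorem says that every fluctuation is created along its time reversal. This is the generalized Onsager--Machlup principle, here with conditioning on a single microscopic configuration.

\medskip\noindent
\textbf{Proof.} The first form of \eqref{adj} follows from \eqref{ham} and \eqref{flow}. For the second, note that $\cI(\rho)=\int\la\rho,\log\rho\ra-\cF(\rho)$ has derivative $\log(\rho/F[\rho])$ along $\cM$, and that $\chi(\rho)\nabla\log\rho=\nabla\rho$.

Fix $f\in C_c^\infty(D;\R^N)$ with $\|f\|_\infty\le1$. The conditional expectation of $\exp\big(M\int\la f,\pi(\tau(-s))\ra\big)$ is
\[
Q_L(f)=\frac1{\mu(\tau^L)}\sum_{\tau'}\mu(\tau')\,e^{M\int\la f,\pi(\tau')\ra}\,p_s(\tau',\tau^L).
\]
Let $\delta>0$ and $s'=s+\delta$. Using $b(s'+\cdot)$ as a competitor in \eqref{point}, we get, uniformly in $\tau'$,
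\[
\mu(\tau')\,e^{M\int\la f,\pi(\tau')\ra}\le g^\otimes(\tau')\exp\Big(M\int\log\la u(s'),e^f\ra+M\int_{s'}^\infty\!\!\int|b|^2+o(M)\Big),\qquad g=\frac{u(s')e^f}{\la u(s'),e^f\ra}.
\]
Let $\tilde u$ solve \eqref{back} on $[\delta,s']$, with the same $b$ and with $\tilde u(s')=g$. Since $g=u(s')$ near $\partial D$, this solution is smooth up to the boundary. It takes values in $\cS$, and its entries are at least $\kappa e^{-2}$. Apply the upper bound of Proposition~\ref{finite} to $\tilde u$, and \eqref{point} to the denominator of $Q_L$. This gives
\begin{equation}\label{Q}
\limsup_{L\to\infty}\frac1M\log Q_L(f)\le\int\Big\la\rho(\delta),\log\frac{\tilde u(\delta)}{u(\delta)}\Big\ra+\int\log\la u(s'),e^f\ra+o_\delta(1).
\end{equation}
Here we replaced $\rho_0$ by $\rho(\delta)$ and $u(0)$ by $u(\delta)$, which by (a) costs an error $o_\delta(1)$ that vanishes as $\delta\to0$.

Since $\log t\le t-1$, the first integral is at most $\int\la v(\delta),\tilde u(\delta)-u(\delta)\ra$. The equations for $v$ and for $\tilde u-u$ are adjoint to each other. On $\partial D$ we have $\tilde u-u=0$ and $\la v,\nabla(\tilde u-u)\ra=\la\one,\nabla(\tilde u-u)\ra=0$. So $\int\la v,\tilde u-u\ra$ is constant in time, and we may evaluate it at time $s'$. Letting $\delta\to0$ in \eqref{Q},
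\[
\limsup_{L\to\infty}\frac1M\log Q_L(f)\le\int\Big(\frac{\la\rho(s),e^f\ra}{\la u(s),e^f\ra}-1+\log\la u(s),e^f\ra\Big)\le\int\la\rho(s),f\ra+C\|f\|_\infty^2 .
\]
Apply this to $\pm\theta f$ with $\theta>0$ small, and use Markov's inequality. A deviation of $\int\la f,\pi(\tau(-s))\ra$ from $\int\la f,\rho(s)\ra$ by any fixed amount then has probability at most $e^{-cM}$ for some $c>0$. Such test functions generate the topology of $\cM$.
\qed

\appendix
\section{Proof of Lemma \ref{repl}}\label{app}
Let $f\ge0$ be a function of $\tau$ with $\|f\|=1$, where the norm is that of $\ell^2$ with counting measure. Let $t_e$ be the swap on the bond $e$. For $i\in\partial\Lambda$, let $\Pi_i$ be the orthogonal projection onto functions of the form $\sqrt{\alpha^i_{\tau_i}}$ times a function of the other slots. Put
\[
\cD(f)=\sum_e\|f\circ t_e-f\|^2+\sum_{i\in\partial\Lambda}\|f-\Pi_if\|^2 .
\]

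\paragraph{A static estimate.} We claim that for $L\ge L_0(\eps)$,
\begin{equation}\label{static}
\Big|\sum_\tau f(\tau)^2R_s(\tau)\Big|\le C\eps M+C\eps L\sqrt{M\cD(f)} .
\end{equation}
Since $\psi_i$ has mean zero under $\alpha^i$, we have $\sum_\tau(\Pi_if)^2\psi_i=0$. Hence $|\sum_\tau f^2\psi_i|\le C\|f-\Pi_if\|$. The boundary term therefore contributes at most $CL\sqrt{L^{d-1}\cD(f)}$, which is within \eqref{static} when $L\ge\eps^{-2}$.

In \eqref{rem}, bonds and points within distance $2\sqrt d\,\eps$ of $\partial D$ contribute $O(\eps M)$. For any other bond $e=(i,j)$, pick slots $i'$ and $j'$ independently and uniformly in the cube of side $2\eps$ around $x_i$. Replacing $\phi_{\tau_i\tau_j}$ by the average of $\phi_{\tau_{i'}\tau_{j'}}$ turns the sum in \eqref{rem} into the integral, up to $O(M/(\eps L))$. The choices for which $i,j,i',j'$ are not distinct contribute an error of the same order.

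For distinct slots, the replacement is effected by the permutation $\varsigma=(i\,i')(j\,j')$. By the Cauchy--Schwarz inequality,
\[
\Big|\sum_\tau f(\tau)^2\big(\phi_{\tau_i\tau_j}-\phi_{\tau_{i'}\tau_{j'}}\big)\Big|\le2\|\phi\|_\infty\|f\circ\varsigma-f\| .
\]
Write $\varsigma$ as a product of at most $C\eps L$ bond swaps inside the cube, choosing the words covariantly under lattice translations. Permutations act isometrically on $\ell^2$, so $\|f\circ\varsigma-f\|$ is at most the sum of $\|f\circ t_{e'}-f\|$ over the letters $e'$ of the word. After summing over $e$ and averaging over $i'$ and $j'$, each bond appears with weight at most $C\eps L$. Finally $\sum_{e'}\|f\circ t_{e'}-f\|\le C\sqrt{M\cD(f)}$, which proves \eqref{static}.

\paragraph{The generator.} Let $\varpi$ be the product measure with marginal $\alpha^i$ for $i\in\partial\Lambda$ and $\bar\rho(x_i)$ elsewhere. Neighbouring marginals differ by $O(1/L)$. Let $r^0$ have the redrawing rates of $r$ and the swap rates $(L^2/\nu)\sqrt{\varpi(t_e\tau)/\varpi(\tau)}$. These rates are reversible for $\varpi$, and $\tilde r_s=r^0(1+O(1/L))$.

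Put $g=f/\sqrt\varpi$, and let $\mathcal E(g)=\frac12\sum_{\tau,\tau'}\varpi(\tau)r^0(\tau,\tau')(g(\tau')-g(\tau))^2$. The total jump rate is $O(L^2M)$. So Young's inequality gives, for the generator $\tilde\cL_s$ with rates $\tilde r_s$,
\[
(g,\tilde\cL_sg)_{\varpi}\le-\tfrac12\mathcal E(g)+CM .
\]
A boundary slot contributes exactly $(\Gamma L^2/\nu)\|f-\Pi_if\|^2$ to $\mathcal E(g)$. A bond contributes at least $cL^2\|f\circ t_e-f\|^2-C$, because $\varpi(t_e\tau)/\varpi(\tau)=1+O(1/L)$. Combining this with \eqref{static},
\[
\big(g,(\tilde\cL_s\pm\eps^{-1}R_s)g\big)_\varpi\le CM+CL\sqrt{M\cD(f)}-cL^2\cD(f)\le C'M,
\]
with $C'$ independent of $\eps$.

\paragraph{Conclusion.} Let $g_s(\tau)$ be the expectation of $\exp(\pm\eps^{-1}\int_s^tR)$ given $\tau(s)=\tau$. The backward equation and the last bound give $-\frac d{ds}\|g_s\|_\varpi^2\le2C'M\|g_s\|_\varpi^2$. Hence $\|g_0\|_\varpi\le e^{C'MT}$. Since $\varpi(\tau)\ge\kappa^{|\Lambda|}$, we get $g_0(\tau)\le e^{CM}$ for every $\tau$. Adding the bounds for the two signs proves the lemma.
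\qed

\begin{thebibliography}{99}

\bibitem{DLS} B.~Derrida, J.~L.~Lebowitz and E.~R.~Speer. Large deviation of the density profile in the steady state of the open symmetric simple exclusion process. \emph{J. Stat. Phys.}, 107:599--634, 2002.

\bibitem{B02} L.~Bertini, A.~De~Sole, D.~Gabrielli, G.~Jona-Lasinio and C.~Landim. Macroscopic fluctuation theory for stationary non-equilibrium states. \emph{J. Stat. Phys.}, 107:635--675, 2002.

\bibitem{B03} L.~Bertini, A.~De~Sole, D.~Gabrielli, G.~Jona-Lasinio and C.~Landim. Large deviations for the boundary driven symmetric simple exclusion process. \emph{Math. Phys. Anal. Geom.}, 6:231--267, 2003.

\bibitem{Van} M.~Vanicat. Exact solution to integrable open multi-species SSEP and macroscopic fluctuation theory. \emph{J. Stat. Phys.}, 166:1129--1150, 2017.

\bibitem{Far} J.~Farfan. Static large deviations of boundary driven exclusion processes. arXiv:0908.1798, 2009.

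\bibitem{BG} T.~Bodineau and G.~Giacomin. From dynamic to static large deviations in boundary driven exclusion particle systems. \emph{Stochastic Process. Appl.}, 110:67--81, 2004.

\bibitem{BD} T.~Bodineau and B.~Derrida. A perturbative approach to the macroscopic fluctuation theory. arXiv:2412.13991, 2024.

\bibitem{SS} S.~Saha and T.~Sadhu. Steady-state density large deviations in driven diffusive systems. arXiv:2501.03164, 2025.

\bibitem{CRW} F.~Casini, F.~Redig and H.~van~Wiechen. A large deviation principle for the multispecies stirring process. arXiv:2410.20857, 2024.

\bibitem{CFG} F.~Casini, R.~Frassek and C.~Giardin\`a. Duality for the multispecies stirring process with open boundaries. arXiv:2312.15532, 2023.

\bibitem{LL} J.-M.~Lasry and P.-L.~Lions. Mean field games. \emph{Jpn. J. Math.}, 2:229--260, 2007.

\bibitem{TKL} J.~Tailleur, J.~Kurchan and V.~Lecomte. Mapping out-of-equilibrium into equilibrium in one-dimensional transport models. \emph{J. Phys. A}, 41:505001, 2008.

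\bibitem{LSU} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva. \emph{Linear and Quasi-linear Equations of Parabolic Type}. American Mathematical Society, 1968.

\bibitem{KOV} C.~Kipnis, S.~Olla and S.~R.~S.~Varadhan. Hydrodynamics and large deviation for simple exclusion processes. \emph{Comm. Pure Appl. Math.}, 42:115--137, 1989.

\bibitem{KL} C.~Kipnis and C.~Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.

\bibitem{Kry} N.~V.~Krylov. \emph{Controlled Diffusion Processes}. Springer, 1980.

\bibitem{B10} L.~Bertini, A.~De~Sole, D.~Gabrielli, G.~Jona-Lasinio and C.~Landim. Lagrangian phase transitions in nonequilibrium thermodynamic systems. arXiv:1005.1489, 2010.

\bibitem{BKP} G.~Bunin, Y.~Kafri and D.~Podolsky. Non differentiable large-deviation functionals in boundary-driven diffusive systems. arXiv:1207.6117, 2012.

\bibitem{Lig} T.~M.~Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

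\bibitem{DZ} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}. Second edition, Springer, 1998.

\end{thebibliography}

\end{document}
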